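\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sP}{\mathsf P}
\newcommand{\sJ}{\mathsf J}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{The Bochner--Riesz problem on the first Heisenberg group}
\author{Claude}
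\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every $1\le p\le\infty$, the critical index for the $L^p$ boundedness of the Bochner--Riesz means of the sub-Laplacian on the three-dimensional Heisenberg group. It equals
$\max\{0,\frac53|\frac1p-\frac12|-\frac16,\,3|\frac1p-\frac12|-\frac12\}$.
In particular, the means of every positive order are bounded exactly when $5/3\le p\le5/2$, so the analogue of the Euclidean Bochner--Riesz conjecture is false. Apart from $p=2$, the index was previously known for $p\le 8/7$ and $p\ge8$, by work of M\"uller, Niedorf, Seeger and Stovall. The new lower bound comes from the high-order vanishing of a Jacobian, as in the work of Guo, Wang and Zhang on Bourgain's condition. For the upper bound we prove that wave packets cannot be compressed any further.
\end{abstract}

\section{Introduction}

We begin with the statement of the problem. Let $\HH$ be $\R^3$ with the product $(x,y,t)(x',y',t')=(x+x',y+y',t+t'+xy')$. Its sub-Laplacian is
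\[
L=-X^2-Y^2,\qquad X=\partial_x,\quad Y=\partial_y+x\partial_t .
\]
The Bochner--Riesz problem on $\HH$ asks for which $\delta\ge0$ and $1\le p\le\infty$ one has
\begin{equation}\label{BR}
\|(1-L)_+^\delta f\|_{L^p(\HH)}\lesssim\|f\|_{L^p(\HH)} .
\end{equation}
By dilation, this is the uniform boundedness of the means $(1-L/R)_+^\delta$, and for $p<\infty$ it is equivalent to their convergence in $L^p$ as $R\to\infty$.

For the Laplacian, the problem was solved in the plane by Carleson and Sj\"olin \cite{CS}, and in higher dimensions in the recent preprints \cite{OAI}. On $\R^3$ the critical index is
\[
\delta_{\rm Euc}(p)=\max\big\{0,\ 3\big|\tfrac1p-\tfrac12\big|-\tfrac12\big\}.
\]
On $\HH$, the multiplier theorem of M\"uller and Stein \cite{MS} and Hebisch \cite{He} gives \eqref{BR} for $\delta>1$ and all $p$. Thus at $p=1,\infty$ the index is governed by the topological dimension $3$. Martini showed that $\delta\ge\delta_{\rm Euc}(p)$ is always necessary (see the introduction of \cite{MNSS}). The usual route to sharp results for $1<p<\infty$ is closed, since M\"uller \cite{Mu2} proved that $L$ has no Stein--Tomas theorem; he obtained estimates in mixed norms instead \cite{Mu1}. The first sharp $L^p$ results are due to M\"uller, Niedorf, Seeger and Stovall \cite{MNSS}. They prove a general multiplier theorem on all Heisenberg groups, which on $\HH$ gives \eqref{BR} for
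\[
\delta>\delta_{\rm Euc}(p),\qquad p\le 8/7\ \text{ or }\ p\ge8 .
\]
They list the extension of this range as an open problem.

Our first result is that the Euclidean index is not the answer for all $p$. Set
\begin{equation}\label{index}
\delta(p):=\max\Big\{0,\ \frac53\Big|\frac1p-\frac12\Big|-\frac16,\ 3\Big|\frac1p-\frac12\Big|-\frac12\Big\}.
\end{equation}

\begin{theorem}[Failure of the Euclidean range]\label{thm:neg}
If $\delta<\delta(p)$, then \eqref{BR} fails.
\end{theorem}

The positive results rest on an estimate for a degenerate oscillatory integral operator. Let $a\in C^\infty(\R)$ be real, with $|a''|$ bounded below and $a^{(n)}$ bounded for each $n\ge2$. Let $\psi_0\in C^\infty(\R^2)$ be real and let $\chi\in C_c^\infty(\R^2)$. Write $\xi=(\eta,\tau)$ and $D=-i\nabla_{y,t}$, and define
\begin{equation}\label{phase}
\psi(x;\xi)=\psi_0(\xi)+\int_0^xa(\eta+s\tau)\,ds,\qquad
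\mathcal E_Nf(x,\cdot)=e^{iN\psi(x;D/N)}\chi(D/N)f .
\end{equation}

\begin{theorem}\label{thm:osc}
For $2\le p\le4$, $N\ge1$ and $\eps>0$,
\[
\|\mathcal E_Nf\|_{L^p([0,1]\times\R^2)}\lesssim_\eps N^{\delta(p)+\eps}\|f\|_{L^p(\R^2)},
\]
uniformly for $\psi_0$ in a bounded subset of $C^\infty$.
\end{theorem}

\begin{theorem}[Bochner--Riesz estimates on $\HH$]\label{thm:pos}
If $1\le p\le\infty$ and $\delta>\delta(p)$, then \eqref{BR} holds.
\end{theorem}

Theorems \ref{thm:neg} and \ref{thm:pos} together give the following.

\begin{corollary}
The critical index on $\HH$ is $\delta(p)$. The estimate \eqref{BR} holds for all $\delta>0$ if and only if $5/3\le p\le5/2$. The critical index exceeds $\delta_{\rm Euc}(p)$ if and only if $4/3<p<5/3$ or $5/2<p<4$.
\end{corollary}

We make no claim about the endpoint $\delta=\delta(p)$, or about Heisenberg groups of higher dimension.

Let us explain where the number $5$ comes from. Extending work of Bourgain \cite{Bo}, Guo, Wang and Zhang \cite{GWZ} measure the compression of wave packets by the determinants $\det(M+\nabla_\xi^2\psi)$ along a tube, where $M$ is a constant matrix. For a nondegenerate phase in $\R^3$ satisfying Bourgain's condition, the absolute value of such a determinant has integral $\gtrsim\rho^3$ over each interval of length $\rho$. When the condition fails, some determinant vanishes to higher order. Short pieces of tubes are then compressed, and the Euclidean range of exponents is lost. For the phase \eqref{phase},
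\begin{equation}\label{jac}
\partial_x\nabla_\xi^2\psi=a''(\eta+x\tau)\begin{pmatrix}1&x\\x&x^2\end{pmatrix},\qquad
\det\big(\nabla_\xi^2\psi(x;\xi)-\nabla_\xi^2\psi(0;\xi)\big)\sim x^4 .
\end{equation}
The first matrix has rank one, so the theorems of \cite{GWZ} do not apply, but their mechanism does. The derivative of this matrix is never a multiple of it, and the integral of the determinant over $[0,\rho]$ is $\sim\rho^5$. The same exponent appears in Juillet's measure contraction property of $\HH$ \cite{Ju}. Putting $5$ in place of $n$ in $2n/(n-1)$ gives $5/2$.

Most of the paper shows that this is the worst possible compression. The statement is Theorem \ref{thm:nc}, which takes the place of the polynomial Wolff axioms of \cite{GWZ}. To prove it, we trace wave packets back through many scales at random. We record the size of the resulting distribution in all anisotropic boxes by one function of five variables, which we call a profile. We then prove a maximum principle for profiles.

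Several ingredients come from elsewhere. Multiscale entropy was used for projection problems by Hochman and Shmerkin \cite{HS}, and submodular Lipschitz functions of several scale parameters appear in the work of Cohen, Pohoata and Zakharov \cite{CPZ}. The geometry of our boxes is that of the restricted projection theorem of Gan, Guo and Wang \cite{GGW}, although the only projection estimates we need are two planar counting arguments, one of them Kaufman's \cite{Ka}. The identity \eqref{kinetic} behind the maximum principle is a discrete analogue of the kinetic formulation of conservation laws \cite{LPT}. The bilinear reduction is that of Tao, Vargas and Vega \cite{TVV}.

\medskip
\noindent{\bf Structure of the paper.} In Section \ref{s2} we compute the kernel of a thin spectral multiplier and prove Theorem \ref{thm:neg}. In Section \ref{s3} we deduce Theorem \ref{thm:pos} from Theorem \ref{thm:osc}. In Section \ref{s4} we introduce wave packets and reduce Theorem \ref{thm:osc} to Theorem \ref{thm:nc}. Profiles are constructed in Section \ref{s5}, and the maximum principle is proved in Section \ref{s6}. Section \ref{s7} completes the proof of Theorem \ref{thm:nc}.

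\medskip
\noindent{\bf Notation.} We write $A\lessapprox B$ if $A\le C_\eps N^\eps B$ for all $\eps>0$. From now on $M$ denotes an exponent that may be taken arbitrarily large. For vectors, $\le$, $\wedge$ (minimum) and $\vee$ (maximum) are taken coordinatewise, and $\mathbf e_i$ is a coordinate vector. The left endpoint of an interval $I$ is $x_I$.

\section{The phase function and proof of Theorem \ref{thm:neg}}\label{s2}

\subsection{A formula for the kernel}

Let $F\in C_c^\infty(-1,1)$. Let $\lambda$ and $N$ be large, and put $k=\lambda/N$. Fix $\beta\in C_c^\infty(-1,1)$ equal to $1$ on $[-0.95,0.95]$, and set
\[
\cT=F\big(k(\sqrt L-N)\big),\qquad P=\beta\big(Y/(iN)\big).
\]
The operator $\cT$ is a dilate of $F(\sqrt L-\lambda)$. The operator $P$ is an integral of right translations against an integrable function, so it is bounded on every $L^p$, uniformly in $N$.

Take the Fourier transform in $(y,t)$ at the frequency $N\xi$, where $0<\tau\le2$. Then $P\cT P$ becomes an integral operator in $x$, with a kernel $K(x,x';\xi)$. Write
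\[
v=\eta+x\tau,\qquad v'=\eta+x'\tau,\qquad \Theta(r)=\int_0^r\sqrt{1-s^2}\,ds .
\]

\begin{lemma}\label{lem:kernel}
We have
\begin{equation}\label{kernel}
K=\frac1k\sum_{\sigma,\sigma'=\pm1}\ \sum_le^{iN\varphi}A+O\big((\tau/N)^M\big),\qquad
\varphi=\frac{\sigma\Theta(v)-\sigma'\Theta(v')+\pi l}{\tau}.
\end{equation}
Here $l$ runs over $\Z$ if $\sigma=\sigma'$ and over $\Z+\frac12$ otherwise. All terms vanish unless $v,v'\in\operatorname{supp}\beta$. The amplitudes $A=A_{\sigma,\sigma',l}$ are functions of $v,v',\tau,x-x'$ with the following properties.
\begin{enumerate}
\item[(a)] $|A|\lesssim(k\tau/|l|)^M$ if $l\ne0$, and $|A|\lesssim(k/|x-x'|)^M$ if $l=0$.
\item[(b)] For bounded $x,x'$ and $\tau\ge1/4$, the derivatives of $A$ of order $n$ in $(x,x',\xi)$ are $O\big((1+k^{-1})^n(1+|l|/k)^{-M}\big)$. If $l=0$, then $A$ extends to $|\tau|\le2$ with the same bounds.
\item[(c)] If $k=1$, $l=0$, $\sigma=1$ and $x,x'$ are bounded, then
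$A=\frac1{2\pi}\int F(s)e^{is(x-x')}ds+O(|\xi|+N^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $L$ becomes $-\partial_x^2+N^2v^2$. Its eigenvalues are $\mu N\tau$ with $\mu=2j+1$, and its normalized eigenfunctions are $(N\tau)^{1/4}h_j(\sqrt{N/\tau}\,v)$, where $h_j$ is the Hermite function. We use the Plancherel--Rotach expansion \cite{Ol}: uniformly for $r$ in a compact subset of $(-1,1)$,
\[
h_j(\sqrt\mu\,r)=\mu^{-1/4}\sum_{\sigma=\pm1}e^{i\sigma(\mu\Theta(r)-\pi j/2)}\,b_\sigma(r,\mu^{-1})+O(\mu^{-M}).
\]
Here $b_\sigma$ is a polynomial in $\mu^{-1}$ with smooth coefficients, and $b_\sigma(r,0)=(2\pi)^{-1/2}(1-r^2)^{-1/4}$.

Write $\mu=N\kappa^2/\tau$ and $\kappa=1+s/\lambda$. Then the $j$-th eigenvalue of $\cT$ is $F(s)$, and $r=v/\kappa$. Insert the expansion in the spectral sum and apply Poisson summation in $j$. Since $(N\tau/\mu)^{1/2}dj=ds/k$, the term with indices $\sigma,\sigma',l$ is
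\[
\frac{e^{-i\pi l}}k\beta(v)\beta(v')\int F(s)\,e^{i\mu(\sigma\Theta(v/\kappa)-\sigma'\Theta(v'/\kappa)+\pi l)}\,
b_\sigma\big(\tfrac v\kappa,\tfrac1\mu\big)\overline{b_{\sigma'}\big(\tfrac{v'}\kappa,\tfrac1\mu\big)}\,ds .
\]
At $s=0$ the phase equals $N\varphi$, and factoring out $k^{-1}e^{iN\varphi}$ defines $A$. Because $2\Theta(r)-r\Theta'(r)=\arcsin r$, the $s$-derivative of the phase is
\[
\frac{\kappa}{k\tau}\Big(\sigma\arcsin\frac v\kappa-\sigma'\arcsin\frac{v'}\kappa+2\pi l\Big).
\]
If $l\ne0$, the bracket has size $\sim|l|$. If $l=0$, it equals $\tau(x-x')$ times a smooth nonvanishing function of $(v,v',\kappa)$. Integration by parts in $s$ gives (a) and (b), and (c) can be read off from the formula.
\end{proof}

\subsection{Proof of Theorem \ref{thm:neg}}

By duality we may assume $p\ge2$. Suppose that \eqref{BR} holds. The subordination formula $m(L)=c_\delta\int_0^\infty m^{(\delta+1)}(r)r^\delta(1-L/r)_+^\delta\,dr$, with the Weyl fractional derivative, gives $\|F(\sqrt L-N)\|_{p\to p}\lesssim N^\delta$. Take $k=1$ and an even $F\ge0$ that is not identically zero. It suffices to show that
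\begin{equation}\label{lower}
\|P\cT P\|_{p\to p}\gtrsim N^{1-3/p}\alpha^{1-4/p}\qquad\text{for }N^{-1/3}\le\alpha\le1,
\end{equation}
since $\alpha=N^{-1/3}$ and $\alpha=1$ give the two nonzero terms of \eqref{index}.

Let $\psi(x;\xi)=\int_0^x\sqrt{1-(\eta+s\tau)^2}\,ds$, and let $\tau_0$ be a small constant. Choose nonnegative bump functions $\zeta$ on $[\frac14,\frac12]$ and $G$ on $[-\tau_0,\tau_0]\times[\tau_0,2\tau_0]$, and put
\[
f(x,y,t)=\zeta(x)\int e^{iN(y\eta+t\tau+\psi(x;\xi))}G(\eta/\alpha,\tau)\,d\xi .
\]
By \eqref{jac}, $\nabla_\xi^2\psi$ is definite for $x\in\operatorname{supp}\zeta$. The Fourier transform of $G(\eta/\alpha,\tau)$ has bounded $L^1$ norm, so stationary phase gives $\|f\|_\infty\lesssim N^{-1}$. Also $\|f\|_2^2\sim N^{-2}\alpha$. Hence $\|f\|_p\lesssim N^{-1}\alpha^{1/p}$.

For $|x|\le\tau_0$, Lemma \ref{lem:kernel} gives
\[
\int K(x,x';\xi)\zeta(x')e^{iN\psi(x';\xi)}dx'=e^{iN\psi(x;\xi)}\big(c_0+O(\tau_0+N^{-1})\big),
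\]
with $c_0=\frac1{2\pi}\iint F(s)\zeta(x')\cos(sx')\,ds\,dx'>0$. Indeed, the terms with $l\ne0$ sum to $O(\tau_0)$ by (a). The term with $l=0$, $\sigma=-1$ is nonstationary in $x'$. The remaining term has $\varphi=\psi(x;\xi)-\psi(x';\xi)$, and (c) applies.

Now consider the box
\[
|x|\le c/(N\alpha^2),\qquad|y|\le c/(N\alpha),\qquad|t|\le c/N,
\]
with $c$ small. There $|x|\le c\alpha$, so $\psi(x;\xi)=x+O(|x|\alpha^2)$ and $N(y\eta+t\tau+\psi)=Nx+O(c)$. Thus $|P\cT Pf|\gtrsim\alpha$ on a set of measure $\sim(N\alpha)^{-3}$, which proves \eqref{lower}. \qed

\section{Reducing Theorem \ref{thm:pos} to Theorem \ref{thm:osc}}\label{s3}

We use two known results. The first \cite{MS,He} is that $\|m(L)\|_{1\to1}\lesssim\|m\|_{H^s}$ for $s>3/2$ and $m$ supported in a fixed compact set. In particular
\begin{equation}\label{Linfty}
\|F(\sqrt L-\lambda)\|_{\infty\to\infty}\lesssim\lambda^{1+\eps}.
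\end{equation}
The second is the one-dimensional local smoothing estimate: for $\tilde\chi\in C_c^\infty(0,\infty)$, $2\le p\le4$ and $R\ge1$,
\begin{equation}\label{1d}
\frac1R\int_{-R}^R\big\|e^{is/D_t}\tilde\chi(D_t)g\big\|_{L^p(\R)}^p\,ds\lesssim R^\eps\|g\|_{L^p(\R)}^p .
\end{equation}
This is a form of the Carleson--Sj\"olin theorem. It follows by interpolating the estimate for elliptic phases and $p>4$ in \cite[\S3]{RS} with $p=2$.

Decompose the multiplier in \eqref{BR} dyadically. By duality, and by interpolation with $p=2$ and with \eqref{Linfty}, it suffices to prove
\begin{equation}\label{goal}
\|F(\sqrt L-\lambda)\|_{p\to p}\lesssim\lambda^{\delta(p)+C\eps},\qquad p\in\{5/2,4\},
\end{equation}
uniformly for $F$ in a bounded subset of $C_c^\infty(-1,1)$.

Using the Hilbert transform in $t$ and the symmetry $(y,t)\mapsto(-y,-t)$, we restrict to $D_t>0$. Decompose dyadically according to $D_t\sim k\lambda$, where $k_0\le k\lesssim\lambda$ and $k_0\sim\lambda^{-\eps}$. The piece $k=k_0$ includes all lower frequencies. After a dilation the pieces become
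\[
\cT_k=F\big(k(\sqrt L-N)\big)\chi_k(D_t/N)1_{D_t>0},\qquad N=\lambda/k,
\]
with $\chi_k$ supported in $[\frac12,2]$ for $k>k_0$, and in $[-2,2]$ for $k=k_0$.

\medskip\noindent\underline{Step 1.} Small $N$. Suppose $N\le\lambda^\eps$. Let $\Pi_j$ be the projection onto the subspace where $L=(2j+1)D_t$. Then $\cT_k$ is a sum of $O(N)$ operators
\[
F\big(k(\sqrt{(2j+1)D_t}-N)\big)\cdot\Pi_j\chi_k(D_t/N).
\]
The first factor is a bump function of $D_t$, so it has norm $O(1)$. In exponential coordinates $(z,t)$, the second has the kernel $c\int e^{i\tau t}\chi_k(\tau/N)L_j(\tau|z|^2/2)e^{-\tau|z|^2/4}\tau\,d\tau$, with $L_j$ the Laguerre polynomial. Its $L^1$ norm is $O(N^C)$. This is acceptable, so from now on $N\ge\lambda^\eps$.

All operators below have $L^6$ norm $O(\lambda^C)$, with $C$ independent of $M$. By interpolation, we may discard any of them whose $L^2$ norm is $O(\lambda^{-M})$.

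\medskip\noindent\underline{Step 2.} Removing the turning points. Let $Y_1,Y_2,Y_3$ be the rotations of $Y$ by $0,\pi/3,2\pi/3$ in the span of $X$ and $Y$, and put $P_i=\beta(Y_i/(iN))$. For fixed $\xi$ let $\hbar=\tau/N$. Then $L/N^2=\hbar^2D_v^2+v^2$, and $P_i$ is the semiclassical Weyl quantization of $\beta$ composed with a linear form. Near the unit circle, the symbols of the three operators $1-P_i$ have disjoint supports. Consider a product of $P_i$'s and $(1-P_i)$'s that contains $1-P_i$ for two different $i$. By the symbolic and functional calculus \cite[Chapters 4 and 14]{Zw}, its composition with $\cT_k$, on either side, has $L^2$ norm $O(N^{-M})$.

Define $\mathcal P_iS=P_iSP_i$, so that $(1-\mathcal P_i)S=(1-P_i)S+P_iS(1-P_i)$. When $(1-\mathcal P_1)(1-\mathcal P_2)(1-\mathcal P_3)\cT_k$ is expanded by this rule, each term has two factors $1-P_i$ on the same side. So this operator may be discarded, and it remains to bound the operators $P_i\cT_kP_i$. Rotations are automorphisms preserving $L$ and $D_t$. Hence it suffices to bound $P\cT_kP$.

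\medskip\noindent\underline{Step 3.} Summing over $l$. Apply Lemma \ref{lem:kernel} and discard the error term. If $k>k_0$, the kernel is supported in $|x-x'|\le4$. If $k=k_0$, then (a) and Schur's test let us discard the terms with $l\ne0$ and the region $|x-x'|>4$. By left invariance we may now assume that the input $f$ is supported in $0\le x'\le1$. Then $x$ and $\xi$ are bounded.

Extend $\sqrt{1-v^2}$ from an interval containing $\operatorname{supp}\beta$ to a function $a$ as in \eqref{phase}, and let $\Theta$ denote its primitive. Expand $\chi_kA$ in a Fourier series in $(x,\xi)$. By (b), this removes the amplitude at the cost of a factor $\lambda^{C\eps}(1+|l|/k)^{-3}$. Then use Minkowski's inequality in $l$ and $x'$. Note that Theorem \ref{thm:osc} holds on any bounded $x$-interval, by a shear in $\xi$.

If $k=k_0$, then $\varphi=\sigma\int_{x'}^xa(\eta+s\tau)ds$, and Theorem \ref{thm:osc} applies directly. If $k>k_0$, then for each $s\in[l,l+1]$ the phase $\varphi-\pi s/\tau$ has the form \eqref{phase} on $\tau\sim1$, with $\sigma a$ in place of $a$ and with $\psi_0$ in a bounded set. Theorem \ref{thm:osc} therefore bounds the $L^p$ norm of the main terms by
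\[
\lambda^{C\eps}N^{\delta(p)}\int_0^1\frac1k\sum_l\Big(1+\frac{|l|}k\Big)^{-3}\int_l^{l+1}\big\|e^{i\pi sN^2/D_t}\tilde\chi(D_t/N)f(x',\cdot)\big\|_{L^p(\R^2)}\,ds\,dx' .
\]
By \eqref{1d}, rescaled by $N$, this is $\lesssim\lambda^{\delta(p)+C\eps}\|f\|_p$. Summing over the $O(\log\lambda)$ values of $k$ gives \eqref{goal}. \qed

\section{Preliminaries for the proof of Theorem \ref{thm:osc}}\label{s4}

The kernel of $\mathcal E_N$ decays rapidly outside a bounded set, so we may assume that $f$ is supported in the unit ball. Split $f$ into level sets, and treat the pieces with very small $L^2$ norm by Bernstein's inequality. By interpolation, it then suffices to prove for $u=\mathcal E_Nf$ that
\begin{equation}\label{restricted}
\|u\|_{5/2}^{5/2}\lessapprox\|f\|_2^2,\qquad\|u\|_4^4\lessapprox N\|f\|_2^2,
\qquad\text{if }|f|\le1\text{ and }\|f\|_2\ge N^{-C}.
\end{equation}
These assumptions on $f$ remain in force, and we ignore errors of size $O(N^{-M})$.

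\subsection{Wave packet decomposition}

We regard $x$ as time, and $u(x)$ as a function of $y$ and $\tilde t=t-xy$. The dual variables are $Nv$ and $N\tau$, where $v=\eta+x\tau$. Let $U(x,x')$ be the unitary propagator defined by \eqref{phase}, so that $u(x)=U(x,x')u(x')$. A \emph{trajectory} is a solution $Z=(Z_1,\dots,Z_4)$ of
\[
\dot Z_1=0,\qquad\dot Z_2=Z_1,\qquad\dot Z_3=-a'(Z_2),\qquad\dot Z_4=-Z_3 .
\]
Its coordinates correspond to $(\tau,v,y,\tilde t)$. Any two trajectories satisfy
\begin{equation}\label{chain}
|\dot Z_{i+1}-\dot Z_{i+1}'|\sim|Z_i-Z_i'|,\qquad i=1,2,3.
\end{equation}
Successive integration gives the following \emph{stability} property. Suppose that $|I|r_i\lesssim r_{i+1}$ for $i=1,2,3$. If $|Z_i-Z_i'|\le r_i$ for all $i$ at one point of $I$, then $|Z_i-Z_i'|\lesssim r_i$ throughout $I$.

Put
\[
\mathbf w=(-\tfrac32,-\tfrac12,\tfrac12,\tfrac32),\qquad b(g,c)=(c,c,c,c)+g\mathbf w,\qquad b^*(g)=b(g,\tfrac12).
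\]
For $b\in\R^4$, a \emph{$b$-box} is a set $\prod_iN^{-b_i}[n_i,n_i+1)$ with $n\in\Z^4$. For $0\le g\le\frac12$, let $\cI_g$ be the partition of $[0,1]$ into dyadic intervals of length in $(N^{-g}/2,N^{-g}]$. For $I\in\cI_g$ let
\[
r_i=r_i(I)=N^{-1/2}|I|^{w_i}\sim N^{-b_i^*(g)},\qquad\LL_I=\prod_{i=1}^4r_i\Z .
\]
Note that $Nr_1r_4=Nr_2r_3=1$. Fix a real $\Omega_0\in C_c^\infty((-1,1)^2)$ such that the integer translates of $\Omega_0^2$ sum to $1$. For a suitable constant $C_0$, the functions $\phi_R$ given by
\[
\widehat{\phi_R}(Nv,N\tau)=\frac{C_0}{N\sqrt{r_1r_2}}\,e^{-iN(vR_3+\tau R_4)}\,\Omega_0\Big(\frac{\tau-R_1}{r_1},\frac{v-R_2}{r_2}\Big),\qquad R\in\LL_I,
\]
form a Parseval frame of $L^2(\R^2)$. The index $R$ is understood to carry its interval $I$. Let $Z^R$ be the trajectory with $Z^R(x_I)=R$, and set
\[
\phi_R(x)=U(x,x_I)\phi_R,\qquad\gamma_R=\langle u(x_I),\phi_R\rangle,\qquad\nu_I(B)=\sum_{R\in\LL_I\cap B}|\gamma_R|^2 .
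\]
Then $u(x)=\sum_{R\in\LL_I}\gamma_R\phi_R(x)$ and $\nu_I(\R^4)\lesssim\|f\|_2^2$.

\begin{lemma}\label{lem:wp}
For $x\in I$, the function $\phi_R(x)$ has the same form as $\phi_R$, with $R$ replaced by $Z^R(x)$ and $\Omega_0$ by a function in a bounded subset of $C_c^\infty([-2,2]^2)$. If $I\subset I'$ and $R\in\LL_I$, then $\gamma_R=\sum_{Q\in\LL_{I'}}\cU_{RQ}\gamma_Q$, where $\|\cU\|_{\ell^2\to\ell^2}\le1$ and
\begin{equation}\label{matrix}
|\cU_{RQ}|\lesssim\frac{|I|}{|I'|}\Big(1+\max_i\frac{|Z_i^Q(x_I)-R_i|}{\max(r_i(I),r_i(I'))}\Big)^{-M}.
\end{equation}
\end{lemma}

\begin{proof}
With $d=x-x_I$, the phase of the Fourier transform of $\phi_R(x)$ is
\[
N\Big(\int_0^da(v-s\tau)\,ds-(v-d\tau)R_3-\tau R_4\Big).
\]
Write $Z=Z^R(x)$. The $(v,\tau)$-gradient of the phase at $(Z_2,Z_1)$ is $-N(Z_3,Z_4)$. In the variables $(\tau/r_1,v/r_2)$, its derivatives of order $n\ge2$ are $O(N|I|r_2^n)=O(1)$. This proves the first assertion. In particular, $\phi_R(x)$ is an $L^2$-normalized function that decays rapidly away from the $r_3\times r_4$ rectangle centered at $(Z_3,Z_4)$.

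Put $\cU_{RQ}=\langle\phi_Q(x_I),\phi_R\rangle$. The norm bound holds because both frames are Parseval. The bound \eqref{matrix} follows from the Fourier supports and the spatial decay, since $r_3r_4=|I|^2/N$.
\end{proof}

For $I\in\cI_g$ and a $b(g,c)$-box $B$, define the \emph{density}
\[
D(I,B)=N^{2c+2g}\nu_I(B).
\]
This is the mass of $B$ divided by the area of its projection to the $(y,\tilde t)$-plane. Put
\[
\Psi(g,c)=N^{-g}\sum_{I\in\cI_g}\sum_B\nu_I(B)D(I,B)^{1/4}.
\]

\begin{lemma}\label{lem:trivial}
Let $0\le g\le\frac12$ and $0\le c\le\frac12$. Then $D(I,B)\lessapprox N^{4g}$. If $(g',c')$ is another such pair, with $0\le g-g'\le\eps$ and $|c-c'|\le\eps$, then $\Psi(g,c)\lesssim N^{C\eps}\Psi(g',c')$.
\end{lemma}

\begin{proof}
First let $g=0$. Then $\gamma_R=\langle f,e^{-iN\psi_0(D/N)}\bar\chi(D/N)\phi_R\rangle$. For $R\in B$, the functions paired with $f$ here are negligible outside one disc of radius $N^{\eps-c}$. Bessel's inequality and $|f|\le1$ give $\nu_I(B)\lessapprox N^{-2c}$.

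Now let $g'\le g$ and $I\subset I'\in\cI_{g'}$. By Lemma \ref{lem:wp}, $\nu_I(B)$ is bounded by the $\nu_{I'}$-mass of those $Q$ for which $Z^Q(x_I)$ lies in the $N^\eps$-dilate of a $(b(g,c)\wedge b(g',c))$-box meeting $B$. By stability, these $Q$ lie in $\lessapprox N^{2(g-g')}$ of the $b(g',c)$-boxes. For fixed $I$, each such box arises from $\lessapprox N^{2(g-g')}$ boxes $B$. Taking $g'=0$ gives the first assertion. The second follows too, since changing $c$ by $\eps$ splits each box into $N^{O(\eps)}$ pieces.
\end{proof}

Roughly speaking, the next theorem says that a typical wave packet sees density $D$ for at most a fraction $D^{-1/4}$ of the time. This is exactly what \eqref{jac} predicts.

\begin{theorem}[Non-concentration estimate]\label{thm:nc}
Uniformly for $g,c\in[0,\frac12]$, we have $\Psi(g,c)\lessapprox\|f\|_2^2$.
\end{theorem}

\subsection{Reducing to the non-concentration estimate}

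Assuming Theorem \ref{thm:nc}, we prove \eqref{restricted}. Let $q=p/2\in\{5/4,2\}$. Take a smooth Whitney partition of unity $m_{\alpha,n}(v_1,v_2)$ on a large square, with $\alpha$ dyadic, $N^{-1/3}\le\alpha\le1$, and $n\in\Z$. Thus $m_{\alpha,n}$ is a bump function adapted to $|v_1-n\alpha|,|v_2-n\alpha|\lesssim\alpha$, and $|v_1-v_2|\sim\alpha$ on its support unless $\alpha\sim N^{-1/3}$. Let $\mathcal B_{\alpha,n}$ be the corresponding bilinear Fourier multiplier in $y$. Then $u^2=\sum\mathcal B_{\alpha,n}(u,u)$. For fixed $\alpha$, the $y$-frequencies of the terms lie in boundedly overlapping intervals. Interpolation between $L^1$ and $L^2$, as in \cite{TVV}, gives
\begin{equation}\label{whitney}
\|u\|_p^p\lessapprox\max_\alpha\sum_n\|\mathcal B_{\alpha,n}(u,u)\|_q^q .
\end{equation}

Write $\alpha=N^{-\kappa}$. Choose $g\in[\kappa,\frac{1-\kappa}2]$ and $c=\kappa+\frac g2\le\frac12$, so that
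\[
b=b(g,c)=(\kappa-g,\ \kappa,\ \kappa+g,\ \kappa+2g),\qquad b_1\le0,\quad b_3\le1-\kappa,\quad b_4\le1 .
\]
Let $\chi_0\in C_c^\infty$ equal $1$ on the $\tau$-support of $\chi$. For $I\in\cI_g$ write $u=\sum_Bu_B$, where $B$ runs over the $b$-boxes and
\[
u_B(x)=\chi_0(D_{\tilde t}/N)\sum_{R\in\LL_I\cap B}\gamma_R\phi_R(x),\qquad\|u_B(x)\|_2^2\lesssim\nu_I(B).
\]
We claim that, on $I\times\R^2$,
\begin{equation}\label{bilinear}
\|\mathcal B_{\alpha,n}(u_B,u_{B'})\|_1^2\lesssim N^{-2g}\nu_I(B)\nu_I(B'),\qquad
\|\mathcal B_{\alpha,n}(u_B,u_{B'})\|_2^2\lesssim\frac N\alpha\,\nu_I(B)\nu_I(B').
\end{equation}
The first bound is Cauchy--Schwarz. For the second, let $(\eta_j,\tau_j)$ be the frequency variables of the two factors at time $x_I$, so that $v_j=\eta_j+(x-x_I)\tau_j$. Apply Plancherel in $(y,\tilde t)$, and Cauchy--Schwarz in the bounded variable $\tau_1$. For fixed $\tau_1$, $\tau_2$ and $\eta_1+\eta_2$, we are left with an oscillatory integral operator from $L^2(d\eta_1)$ to $L^2(dx)$. Its amplitude is $m_{\alpha,n}(v_1,v_2)$, and its phase has mixed derivative $N(a'(v_1)-a'(v_2))$. Both variables range over intervals of length $O(\alpha)$. After rescaling both by $\alpha$, H\"ormander's $L^2$ theorem \cite{Ho} bounds the square of its norm by $C\alpha^2(N\alpha^3)^{-1}$. If $\alpha\sim N^{-1/3}$, this bound is trivial. The normalization of the Fourier transforms contributes a factor $N^2$, and \eqref{bilinear} follows.

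The cutoff $\chi_0$ spreads a function by $1/N\le N^{-b_4}$ in $\tilde t$, and $\mathcal B_{\alpha,n}$ spreads it by $1/(N\alpha)\le N^{-b_3}$ in $y$. Since $b_1\le0$, the boxes with $\nu_I(B)\ne0$ have only $O(1)$ positions in the first coordinate. By Lemma \ref{lem:wp} and stability, up to rapidly decaying tails, each $B$ interacts with $\lessapprox1$ pairs $(n,B')$. Moreover, for fixed $n$, each point of $I\times\R^2$ receives contributions from $\lessapprox1$ pairs $(B,B')$. H\"older's inequality and \eqref{bilinear} now give
\begin{align*}
\sum_n\|\mathcal B_{\alpha,n}(u,u)\|_q^q&\lessapprox N^{-g(2-q)+(1+\kappa)(q-1)}\sum_{I,B}\nu_I(B)^q\\
&=N^{(1-\kappa-2g)(q-1)}\,N^{-g}\sum_{I,B}\nu_I(B)D(I,B)^{q-1}.
\end{align*}
For $q=5/4$ take $g=(1-\kappa)/2$. The right side is then $\Psi(g,c)$. For $q=2$ take $g=\kappa$. Lemma \ref{lem:trivial} gives $D\lessapprox N^{3\kappa}D^{1/4}$, so the right side is $\lessapprox N\Psi(g,c)$. By \eqref{whitney} and Theorem \ref{thm:nc}, this proves \eqref{restricted}.

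\section{Profiles}\label{s5}

\subsection{Definition of profiles}

Fix a rational $g_*\in(0,\frac12]$. Let $\cD$ be the set of $z=(b,T)\in\R^4\times[0,g_*]$ such that
\[
b_{i+1}-b_i\le T\quad(i=1,2,3),\qquad b\le b^*(g)\ \text{ for some }g\in[0,g_*].
\]
The first condition says that $b$-boxes are stable over intervals in $\cI_T$. The second says that they are large enough to contain a wave packet. The set $\cD$ is a convex rational polyhedron. We write $z(g,c)=(b(g,c),g)$, which lies in $\cD$ for $0\le g\le g_*$ and $c\le\frac12$.

Let $S:\cD\to\R$ and $i\in\{1,2,3\}$. We call $(d,d',d'')$ an \emph{$i$-slope} of $S$ if for every $\eps>0$ there are $h>0$ and $(b,T)$ with $b_{i+1}-b_i=T$ and the following property. Whenever $r,r',r''\in[0,h]$ and $r'-r\le r''$, the point
\[
z_{r,r',r''}=(b+r\mathbf e_i+r'\mathbf e_{i+1},\ T+r'')
\]
lies in $\cD$, and $|S(z_{r,r',r''})-S(b,T)-dr-d'r'-d''r''|\le\eps h$.

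\begin{definition}\label{def:profile}
A \emph{profile} consists of a function $S:\cD\to[0,\infty)$ and a nonincreasing function $\fm:[0,g_*]\to\R$ with the properties below, in which
\[
V(g,c):=2c+3g-S(z(g,c)).
\]
\begin{enumerate}
\item[(P1)] $S$ is nondecreasing, and $1$-Lipschitz for the $\ell^1$ norm.
\item[(P2)] $S(z\vee z')+S(z\wedge z')\le S(z)+S(z')$ whenever all four points lie in $\cD$.
\item[(P3)] If $g<g'$, $b\le b^*(g)$ and $(b,g)\in\cD$, then
\[
S(b,g')-S(b,g)\ge g'-g+\fm(g')-\fm(g).
\]
\item[(P4)] If $g<g'\le T$, then
\[
V(g',\tfrac12)+\fm(g')-V(g,\tfrac12)-\fm(g)\le2S(b^*(g),T)-2S\big(b^*(g)\wedge b^*(g'),T\big).
\]
\item[(P5)] If $(d,d',d'')$ is an $i$-slope with $d''>0$, then $d\le d'$, and either $d=0$ or $d'\ge d''$.
\end{enumerate}
\end{definition}

In our construction, (P3) will come from orthogonality, (P4) from the uncertainty principle, and (P5) from counting incidences in the plane.

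\subsection{Random chains of wave packets}

Suppose we are given a sequence $N\to\infty$. For each $N$, suppose we have $f$ and $\psi_0$ as in Section \ref{s4}, and a nonempty set $\mathcal A$ of pairs $(I,R)$ with $I\in\cI_{g_*}$, $R\in\LL_I$ and $|\gamma_R|\ge N^{-10}$. We construct a profile from these data.

Let $m=m(N)\to\infty$ sufficiently slowly. Put $\eps_m=m^{-2}$, $g_j=jg_*/m$ and $K=N^{g_*/m}$. Choose $(I_m,R_m)\in\mathcal A$ with probability proportional to $|\gamma_{R_m}|^2$. Let $I^T\in\cI_T$ be the interval containing $I_m$, and let $I_j=I^{g_j}$. We choose $R_{m-1},\dots,R_0$ in turn, with $R_j\in\LL_{I_j}$.

Suppose that $R=R_j$ has been chosen and that $|\gamma_R|\ge N^{-20}$. Let $B$ be the $(b^*(g_{j-1})\wedge b^*(g_j))$-box containing $R$. By \eqref{matrix} and pigeonholing, there is a dyadic $\ell=\ell(R)$ such that the set
\[
\cQ(R)=\{Q\in\LL_{I_{j-1}}:\ Z^Q(x_{I_j})\in N^{\eps_m}B,\ \ \ell\le|\gamma_Q|<2\ell\}
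\]
satisfies $|\gamma_R|\le N^{\eps_m}|\sum_{Q\in\cQ(R)}\cU_{RQ}\gamma_Q|$. Here $N^{\eps_m}B$ is the concentric dilate. Put $n(R)=\#\cQ(R)$ and $n_j=n(R_j)$. We choose $R_{j-1}$ uniformly from $\cQ(R_j)$.

By \eqref{matrix},
\begin{equation}\label{uncertainty}
|\gamma_{R_j}|\le N^{O(\eps_m)}K^{-1}n_j\,|\gamma_{R_{j-1}}| .
\end{equation}
By stability, $n_j\le N^{O(\eps_m)}K^2$. Hence the bound $|\gamma_{R_j}|\ge N^{-20}$ persists down to $j=0$, and there are only $N^{O(1)}$ possible chains. For fixed $I_j$, the set $\cQ(R)$ depends only on $(B,\ell)$, and each $Q$ lies in $N^{O(\eps_m)}$ of these sets. Applying $\|\cU\|\le1$ to each $(B,\ell)$ gives, for fixed $I_j$ and $Q$,
\begin{equation}\label{bessel}
\sum_{R:\ Q\in\cQ(R)}\frac{|\gamma_R|^2}{n(R)|\gamma_Q|^2}\le N^{O(\eps_m)} .
\end{equation}
Finally, write $Z^j=Z^{R_j}$. Stability gives
\begin{equation}\label{close}
|Z_i^j(x)-Z_i^{j-1}(x)|\lesssim N^{\eps_m}\max(r_i(I_{j-1}),r_i(I_j)),\qquad x\in I_j .
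\end{equation}

For a random variable $\sX$, let $\imath(\sX)$ be $-\log_N$ of the probability of the value taken by $\sX$. Put $\imath(\sX|\sY)=\imath(\sX,\sY)-\imath(\sY)$. If $\omega\ge0$ is a function with $\sum_{\sX}\omega(\sX,\sY)\le1$ for every value of $\sY$, then
\begin{equation}\label{markov}
\imath(\sX|\sY)\le-\log_N\omega(\sX,\sY)+\eps_m
\end{equation}
outside an event of probability at most $N^{-\eps_m}$. Write $\sX\preceq\sY$ if each value of $\sY$ is compatible with at most $N^{o(1)}$ values of $\sX$. With probability $1-o(1)$,
\begin{align}
\sX\preceq\sY&\ \Longrightarrow\ \imath(\sX)\le\imath(\sX,\sY)\le\imath(\sY)+o(1),\label{info1}\\
\sZ\preceq\sX\text{ and }\sZ\preceq\sY&\ \Longrightarrow\ \imath(\sX,\sY)+\imath(\sZ)\le\imath(\sX)+\imath(\sY)+o(1).\label{info2}
\end{align}
The first follows from \eqref{markov} with $\omega$ uniform. For the second, take $\omega=\PP(\sX|\sZ)$ to get $\imath(\sX|\sY,\sZ)\le\imath(\sX|\sZ)+o(1)$, and then use the first.

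Let $z=(b,T)\in\cD$ and $g$ be rational, with $b\le b^*(g)$. Put $j(g)=\lfloor mg/g_*\rfloor$ and
\[
\sX_g(z)=\big(I^T,\ \text{the $b$-box containing }Z^{j(g)}(x_{I^T})\big).
\]
By stability, $\sX_g(z)$ determines $Z_i^{j(g)}$ on all of $I^T$, up to $O(N^{-b_i})$. The admissible $g$ for a given $b$ form an interval. Summing \eqref{close} over this interval at a point of $I_m$, and using stability on $I^T$, we get $\sX_g(z)\preceq\sX_{g'}(z)$ for any two admissible values. We therefore drop the subscript. For $T\ge g$, the variables $\sX(b^*(g),T)$ and $(I^T,R_{j(g)})$ are related by $\preceq$ in both directions.

The quantities $\imath(\sX_g(z))$ and $\log_N|\gamma_{R_{j(g)}}|^2$ are countable in number, and each is bounded with probability $1-o(1)$. Pigeonhole the values of a slowly growing finite list of them to precision $1/m$, and pass to a diagonal subsequence. We obtain events $\cG$ with $\PP(\cG)\ge N^{-o(1)}$ such that, for each rational $z$ and $g$, uniformly on $\cG$,
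\[
\imath(\sX(z))\to S(z),\qquad\log_N|\gamma_{R_{j(g)}}|^2\to\theta(g).
\]
Before pigeonholing, we remove the exceptional events of a slowly growing list of instances of \eqref{markov}--\eqref{info2}. Thus each instance used below holds on $\cG$ for large $N$. Define
\begin{equation}\label{defm}
\fm(g)=\theta(g)+S(b^*(g),g)-g .
\end{equation}

\subsection{Properties of the limit}

\begin{lemma}\label{lem:profile}
The pair $(S,\fm)$ extends to a profile.
\end{lemma}

\begin{proof}
It suffices to check the properties at rational points. We then extend $S$ by continuity, and define $\fm$ at irrational points by limits from the right.

\medskip\noindent\underline{(P1) and (P2).} If $z\le z'$, then $\sX(z)\preceq\sX(z')$, and each value of $\sX(z)$ is compatible with $O(N^{|z-z'|_1})$ values of $\sX(z')$. Hence $0\le S(z')-S(z)\le|z-z'|_1$. Two arbitrary points of $\cD$ are compared by first raising both $T$-coordinates to their maximum and then passing to $b\wedge b'$. This proves (P1). Property (P2) follows from \eqref{info2} with $\sZ=\sX(z\wedge z')$, since $\sX(z\vee z')\preceq(\sX(z),\sX(z'))$.

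\medskip\noindent\underline{(P3).} Let $T\ge g_j$. By construction, $\imath(R_{j-1},R_j,I^T)=\imath(R_j,I^T)+\log_Nn_j$. Apply \eqref{markov} to $\imath(R_j|R_{j-1},I^T)$, with $\omega$ proportional to the summand in \eqref{bessel}. The terms $\log_Nn_j$ cancel, and we get
\[
\imath(R_j,I^T)+\log_N|\gamma_{R_j}|^2\le\imath(R_{j-1},I^T)+\log_N|\gamma_{R_{j-1}}|^2+O(\eps_m).
\]
Sum over $j(g)<j\le j(g')$, with $T=g'$. Since $m\eps_m\to0$, the result is
\[
S(b^*(g'),g')+\theta(g')\le S(b^*(g),g')+\theta(g).
\]
This is (P3) for $b=b^*(g)$, and (P2) extends it to smaller $b$. Together with (P1), it also shows that $\fm$ is nonincreasing.

\medskip\noindent\underline{(P4).} Let $k=j(g)$ and $l=j(g')$. By \eqref{defm}, $V(g,\frac12)+\fm(g)=1+2g+\theta(g)$. So by \eqref{uncertainty}, the left side of (P4) is at most
\[
2\sum_{k<j\le l}\log_Nn_j+o(1)=2\,\imath(R_k,\dots,R_{l-1}\,|\,R_l,I^T)+o(1).
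\]
The lengths $r_1(I_j),r_2(I_j)$ increase with $j$, while $r_3(I_j),r_4(I_j)$ decrease. So by \eqref{close}, at the time $x_{I^T}$, the coordinate $Z_i^j$ is within $O(mN^{\eps_m}r_i(I_j))$ of $Z_i^k$ for $i=1,2$, and of $Z_i^l$ for $i=3,4$. Hence $(R_k,R_l,I^T)$ determines the whole chain between $k$ and $l$, up to $(CmN^{\eps_m})^{4m}=N^{o(1)}$ choices. By \eqref{info1}, the last display is therefore at most $2\imath(R_k|R_l,I^T)+o(1)$. Now apply \eqref{info2} to $(R_k,I^T)$, $(R_l,I^T)$ and $\sZ=\sX(b^*(g)\wedge b^*(g'),T)$.

\medskip\noindent\underline{(P5).} Fix $\eps$, and take $h,b,T$ as in the definition of an $i$-slope. The constraints on them define a rational polyhedron, so we may assume that they are rational. Put $H=N^h$ and $\sigma=d+d'$. In the counting estimates below, $\lesssim$ hides factors $H^{O(\eps)}$. Use a single $g$ to define all the variables $\sX(z_{r,r',r''})$. Fix a value of $\sX(b,T)$, conditional on which $\cG$ has probability $N^{-o(1)}$. We consider only the chains in $\cG$ with this value. Put
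\[
\sP=\sX(z_{h,h,0}),\qquad\sJ=I^{T+h},\qquad\sY=\sX(z_{0,h,h}).
\]
Identify $\sP$ with an $H^{-1}$-square in the unit square, by rescaling the coordinates $i$ and $i+1$. Identify $\sJ$ with an interval of length $\sim H^{-1}$ in $[0,1]$, by rescaling $I^T$. Let $\Delta(\cdot,\cdot)$ denote distance plus $H^{-1}$.

If $z\le z'$, then by \eqref{info1} the chains in $\cG$ with a given value of $\sX(z)$ take at most $N^{S(z')-S(z)+o(1)}$ values of $\sX(z')$. Apply this to the points $z_{r,r,0}$ and $z_{0,0,r}$, with $r$ in a rational $\eps h$-net, and to $z_{0,h,h}$. For $H^{-1}\le\rho\le1$ we find:
\begin{itemize}
\item a $\rho$-ball contains $\lesssim(H\rho)^\sigma$ values of $\sP$;
\item a $\rho$-interval contains $\lesssim(H\rho)^{d''}$ values of $\sJ$;
\item each value of $\sJ$ occurs with $\lesssim H^{d'}$ values of $\sY$.
\end{itemize}
Each value of $\sX(z_{h,h,h})$ that occurs has conditional probability $\lesssim H^{-\sigma-d''}$, and $(\sP,\sJ)$ determines it up to $O(1)$ choices. So $\gtrsim H^{\sigma+d''}$ pairs $(\sP,\sJ)$ occur. We call them \emph{incidences}, and attach to each one a value of $\sY$ with which it occurs.

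Suppose that $(\sP,\sJ)$ and $(\sP',\sJ)$ have the same $\sY$, and that so do $(\sP,\sJ')$ and $(\sP',\sJ')$. We claim that
\begin{equation}\label{transversal}
\Delta(\sP,\sP')\,\Delta(\sJ,\sJ')\le C/H .
\end{equation}
We may assume $\sJ\ne\sJ'$; put $\rho=\Delta(\sJ,\sJ')$. Let $Z,Z'$ be trajectories representing $\sP,\sP'$. By stability, $Z_{i+1}-Z_{i+1}'=O(N^{-b_{i+1}}/H)$ at both $x_\sJ$ and $x_{\sJ'}$. By the mean value theorem, \eqref{chain} and $b_{i+1}=b_i+T$, we have $Z_i-Z_i'=O(N^{-b_i}/(H\rho))$ at some time. The function $Z_i-Z_i'$ is constant if $i=1$. Otherwise it varies over $I^T$ by $O(N^{-b_{i-1}-T})$, which is $O(N^{-b_i}/H)$ because $z_{h,h,0}\in\cD$. So the bound holds throughout $I^T$. Integrating it gives $Z_{i+1}-Z_{i+1}'=O(N^{-b_{i+1}}/(H\rho))$ on $I^T$, and \eqref{transversal} follows.

First count pairs of incidences with the same $\sY$, as in \cite{Ka}. By Cauchy--Schwarz there are $\gtrsim H^{2(\sigma+d'')-(d'+d'')}=H^{\sigma+d+d''}$ of them. On the other hand, there are $\lesssim H^\sigma(H\rho)^\sigma$ pairs with $\Delta(\sP,\sP')\sim\rho$, and by \eqref{transversal} each contributes for $\lesssim\rho^{-d''}$ values of $\sJ$. The total is $\lesssim H^{\sigma+\max(\sigma,d'')}$. Letting $\eps\to0$, we get $d+d''\le\max(d+d',d'')$. That is, $d=0$ or $d'\ge d''$.

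Next count pairs of incidences with the same $\sP$. There are $\gtrsim H^{\sigma+2d''}$ of them. Those with $\Delta(\sJ,\sJ')\le\rho$ number $\lesssim H^{\sigma+2d''}\rho^{d''}$. This is less than half of the total if $\rho=H^{-C\eps/d''}$ with $C$ large. By \eqref{transversal}, each remaining pair is determined by its two values of $\sY$, up to $\lesssim\rho^{-\sigma}$ choices. Hence $\sigma+2d''\le2(d'+d'')+O(\eps/d'')$, and so $d\le d'$.
\end{proof}

\section{A maximum principle for profiles}\label{s6}

\begin{theorem}\label{thm:max}
For every profile and every $c\le\frac12$,
\[
V(g_*,c)+5\fm(g_*)\le\sup_{c'\le1/2}V(0,c')+5\fm(0).
\]
\end{theorem}

Let $\Gamma=-\fm'\ge0$, which is defined almost everywhere, and put
\[
W(g,c)=V(g,c)-5\int_0^g\Gamma-\sup_{c'\le1/2}V(0,c'),\qquad W_0(g)=W(g,\tfrac12).
\]
Then $W(0,\cdot)\le0$. Since $\int_0^{g_*}\Gamma\le\fm(0)-\fm(g_*)$, it suffices to show that $W(g_*,\cdot)\le0$.

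Fix $0<\eps<1/20$ and a smooth probability density $\varrho$ supported in $[-\eps,\eps]^5$. For $h=2^{-n}\to0$ set
\[
S_h(z)=\int S(z+h\mathbf y)\varrho(\mathbf y)\,d\mathbf y,\qquad z_h(g,c)=z(g,c)+h\mathbf s,\qquad\mathbf s=(0,0,-2,-2,1).
\]
Let $h\le g\le g_*-3h$ and $c\le\frac12$. The cube of radius $\eps h$ about $z_h(g,c)$ lies in the interior of $\cD$, as one sees by comparing with $b^*(g-h/2)$. By (P1) and (P2),
\[
d_i:=(\partial_iS_h)(z_h(g,c))\in[0,1],\qquad\kappa_{ij}:=-(\partial_i\partial_jS_h)(z_h(g,c))\ge0\quad(i\ne j).
\]
We have $\partial_c=\sum_{j\le4}\partial_j$ and $\partial_g=\sum_{j\le4}w_j\partial_j+\partial_5$. Since $w_j-w_i=j-i$,
\begin{equation}\label{kinetic}
(\partial_g-w_i\partial_c)d_i=-\sum_{j\le4,\ j\ne i}(j-i)\kappa_{ij}-\kappa_{i5},\qquad1\le i\le4 .
\end{equation}
Define four quantities with values in $[0,2]$:
\begin{align*}
\mu_-&=d_1+d_2,&J_-&=\tfrac32d_1+\tfrac12d_2,\\
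\mu_+&=(1-d_3)+(1-d_4),&J_+&=\tfrac12(1-d_3)+\tfrac32(1-d_4).
\end{align*}
We need one lemma in the interior and one on the boundary $c=\frac12$.

\begin{lemma}\label{lem:int}
For almost every $(g,c)\in(0,g_*)\times(-\infty,\frac12)$, every limit point of $(d_1,\dots,d_5)$ as $h\to0$ satisfies $d_5\ge1-\Gamma(g)$. If $\Gamma(g)<1$, it also satisfies $d_1\le d_2$ and $d_3\le d_4$, and either $d_2=0$ or $d_3\ge1-\Gamma(g)$.
\end{lemma}

\begin{lemma}\label{lem:bdry}
For every continuous $H\ge0$ on $[0,g_*]$,
\[
\liminf_{h\to0}\int_h^{g_*-3h}H(g)J_-(g,\tfrac12)\,dg\ge\int_0^{g_*}H\,\big(\tfrac12W_0'+2\Gamma-C\eps\big)\,dg .
\]
\end{lemma}

We postpone their proofs and first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:max}]
Define $W_h$ as $W$, with $S_h(z_h(g,c))$ in place of $S(z(g,c))$. Then $W_h\to W$ uniformly, and
\[
\partial_cW_h=\mu_+-\mu_-,\qquad\partial_gW_h=J_-+J_++1-d_5-5\Gamma .
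\]
Add the cases $i=1,2$ of \eqref{kinetic}. The terms $\kappa_{12}$ cancel, and we get $\partial_g\mu_-+\partial_cJ_-\le0$. Let $G(r)=r_+^2$ and $\tilde G(r)=r_+^3/3$. Then
\begin{equation}\label{energy}
\partial_g\big(G(W_h)\mu_-\big)+\partial_c\big(G(W_h)J_-\big)\le G'(W_h)\,Q_h,
\end{equation}
where
\[
Q_h=\mu_-J_++\mu_+J_-+\mu_-(1-d_5-5\Gamma).
\]

If $\Gamma\ge1$, then $Q_h\le2\mu_-+2\mu_+-4\mu_-=2\partial_cW_h$. If $\Gamma<1$, consider a limit point as in Lemma \ref{lem:int}. It has $J_\pm\le\mu_\pm$ and $1-d_5\le\Gamma$, and either $\mu_-=0$ or $\mu_+\le2\Gamma$. The corresponding limit of $Q_h$ is at most $2\mu_-(\mu_+-2\Gamma)\le0$. By dominated convergence, the positive part of $Q_h1_{\Gamma<1}$ tends to $0$ in $L^1$ on bounded sets.

Since $S\ge0$, there is $c_0$ such that $W$ and all $W_h$ are negative for $c\le c_0$. Integrate \eqref{energy} over $[h,g_*-3h]\times[c_0,\frac12]$. The side $c=c_0$ contributes nothing, and the side $g=h$ contributes $o(1)$. With
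\[
E_h=\int_{c_0}^{1/2}G(W_h)\mu_-\,dc\ \Big|_{g=g_*-3h},
\]
we obtain
\[
E_h+\int_h^{g_*-3h}G(W_0)J_-(g,\tfrac12)\,dg\le2\int_{\{\Gamma\ge1\}}G(W_0)\,dg+o(1).
\]
Apply Lemma \ref{lem:bdry} with $H=G(W_0)$. Its term $2\Gamma$ absorbs the right side, and so
\[
E_h+\tfrac12\tilde G(W_0(g_*))\le C\eps+o(1),
\]
with $C$ independent of $\eps$. Finally, $-\partial_cW_h\le\mu_-$. Hence for $c_0\le c\le\frac12$,
\[
\tilde G(W(g_*,c))\le\tilde G(W_0(g_*))+E_h+o(1)\le2C\eps+o(1).
\]
Letting $h\to0$ and then $\eps\to0$ gives $W(g_*,c)\le0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:int}]
We first show that, near almost every point $z(g,c)$, the function $S$ is approximately a sum of functions of one variable. Multiply \eqref{kinetic} by $5-i$ and sum over $i$:
\[
\sum_{i\le4}(5-i)(\partial_g-w_i\partial_c)d_i=-\sum_{i<j\le4}(j-i)^2\kappa_{ij}-\sum_{i\le4}(5-i)\kappa_{i5}.
\]
The left side is the divergence of a bounded vector field. So for a compact rectangle $\mathcal R\subset(0,g_*)\times(-\infty,\frac12)$, we have $\iint_{\mathcal R}\kappa_{ij}\le C_{\mathcal R}$ for all $i\ne j$. The same computation applies to any mollification of $S$, on any translate of $z(\mathcal R)$ inside $\cD$, with the same constant.

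Near a point of $z(\mathcal R)$, the set $\cD$ is a translate of the closure of the cone
\[
\mathcal C=\{\mathbf y\in\R^5:\ y_{i+1}-y_i<y_5,\ i=1,2,3\}.
\]
Put $S^{g,c,h}(\mathbf y)=h^{-1}\big(S(z(g,c)+h\mathbf y)-S(z(g,c))\big)$. Fix a two-dimensional coordinate rectangle in $\mathcal C$ with rational vertices. Integrate the bound on $\kappa_{ij}$ over this rectangle and remove the mollification. We find that the mixed second difference of $S^{g,c,h}$ over the rectangle is $O(h)$ in $L^1(\mathcal R,dg\,dc)$. This is summable over $h=2^{-n}$. So for almost every $(g,c)$, all these mixed differences tend to $0$. Fix such a point, with $\fm$ differentiable at $g$.

Take a sequence of $h$ along which $(d_1,\dots,d_5)$ converges. Along a subsequence, $S^{g,c,h}$ converges locally uniformly on $\overline{\mathcal C}$. The mixed derivatives of the limit vanish and $\mathcal C$ is convex. So the limit is $\sum_{i=1}^5f_i(y_i)$, with Lipschitz functions $f_i$ on $\R$, and
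\begin{equation}\label{limit}
d_i\to\int f_i'(s_i+y_i)\varrho(\mathbf y)\,d\mathbf y .
\end{equation}
Property (P3) gives $f_5'\ge1-\Gamma(g)$, which proves the first assertion.

Suppose that $\Gamma(g)<1$, and let $i\le3$. For almost every $(y,y')\in\R^2$, the derivatives
\[
\big(f_i'(y),\ f_{i+1}'(y'),\ f_5'(y'-y)\big)
\]
exist. This triple is an $i$-slope of $S$. To see this, take $\mathbf y$ with $(y_i,y_{i+1},y_5)=(y,y',y'-y)$ and with the other two inequalities defining $\mathcal C$ strict, and use the convergence of $S^{g,c,h}$ near $\mathbf y$. By (P5), $f_i'(y)\le f_{i+1}'(y')$ for almost every $(y,y')$. Also by (P5), either $f_2'=0$ almost everywhere or $f_3'\ge1-\Gamma(g)$ almost everywhere. The lemma now follows from \eqref{limit}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bdry}]
Fix $g_0\in(0,g_*)$ and a small $h$, and put $T=g_0+2h$. For $g\in[g_0,g_0+h]$ let
\[
\tilde z(g)=\big(b_1^*(g),\ b_2^*(g),\ b_3^*(g_0)-10\eps h,\ b_4^*(g_0)-10\eps h,\ T\big).
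\]
The cube of radius $\eps h$ about $\tilde z(g)$ lies in the interior of $\cD$, by comparison with $b^*(g_0-3\eps h)$. The point $z_h(g,\frac12)$ has the same first two coordinates as $\tilde z(g)$, and its other coordinates are no larger. By (P2) and the convexity of $\cD$,
\[
J_-(g,\tfrac12)\ge\big(\tfrac32\partial_1S_h+\tfrac12\partial_2S_h\big)(\tilde z(g))=-\frac d{dg}S_h(\tilde z(g)).
\]
Integrating, and using (P1) and then (P4), we get
\begin{align*}
\int_{g_0}^{g_0+h}J_-(g,\tfrac12)\,dg&\ge S(b^*(g_0),T)-S\big(b^*(g_0)\wedge b^*(g_0+h),T\big)-C\eps h\\
&\ge\tfrac12\big[V(\cdot,\tfrac12)+\fm\big]_{g_0}^{g_0+h}-C\eps h .
\end{align*}
Almost everywhere, the derivative of $V(\cdot,\frac12)+\fm$ is $W_0'+4\Gamma$. Multiply by $H(g_0)/h$ and integrate in $g_0$. Since $0\le J_-\le2$ and $H$ is continuous, Fatou's lemma gives the result.
\end{proof}

\section{Finishing the proof of Theorem \ref{thm:nc}}\label{s7}

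By Lemma \ref{lem:trivial}, the theorem holds for $g=0$, and it suffices to prove it for each fixed rational pair $(g_*,c_*)$ with $g_*>0$. Suppose that it fails for such a pair. The boxes of density at most $1$ contribute $O(\|f\|_2^2)$ to $\Psi$. So there are $\eps_0>0$ and a sequence $N\to\infty$, with data $f,\psi_0$ and dyadic numbers $D_0\in[1,N^3]$, such that
\begin{equation}\label{contra}
D_0^{1/4}\mathcal M\ge N^{\eps_0}\|f\|_2^2,\qquad\text{where}\quad\mathcal M=N^{-g_*}\sum_{(I,B):\ D_0\le D(I,B)<2D_0}\nu_I(B).
\end{equation}
Passing to a subsequence, we may assume that the logarithms to base $N$ of $D_0$, $\mathcal M$ and $\|f\|_2$ converge.

Let $\mathcal A$ consist of the pairs $(I,R)$ with $R$ in one of the boxes in this sum and $|\gamma_R|\ge N^{-10}$. Each of these boxes has mass at least $N^{-2}$ and contains $O(N^2)$ lattice points. So $\mathcal A$ retains at least half of the mass of each box. Let $(S,\fm)$ be the profile given by Lemma \ref{lem:profile}.

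At the last scale, a pair $(I,R)\in\mathcal A$ has probability $\sim N^{-g_*}|\gamma_R|^2/\mathcal M$. A pair $(I,B)$ in the sum has probability $\sim N^{-2c_*-3g_*}D_0/\mathcal M$. Therefore
\[
\fm(g_*)=\lim\log_N\mathcal M,\qquad V(g_*,c_*)=\lim\log_N(D_0/\mathcal M).
\]

At the first scale, write $\nu=\nu_{[0,1]}$. Applying \eqref{markov} to $R_0$, with $\omega=|\gamma_{R_0}|^2/\nu(\R^4)$, gives
\[
\fm(0)\le\lim\log_N\|f\|_2^2 .
\]
Next apply \eqref{markov} to $R_0$, conditional on the $b(0,c)$-box $B$ containing it, with $\omega=1_B(R_0)|\gamma_{R_0}|^2/\nu(B)$. We have $\nu(B)\lessapprox N^{-2c}$, by Lemma \ref{lem:trivial} for $c\ge0$ and trivially for $c<0$. This gives $\fm(0)-S(z(0,c))\le-2c$, that is,
\[
V(0,c)+\fm(0)\le0\qquad\text{for all }c\le\tfrac12 .
\]
Theorem \ref{thm:max} now yields
\[
\lim\log_N(D_0\mathcal M^4)=V(g_*,c_*)+5\fm(g_*)\le4\fm(0)\le4\lim\log_N\|f\|_2^2,
\]
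which contradicts \eqref{contra}. This proves Theorem \ref{thm:nc}, and with it Theorems \ref{thm:osc} and \ref{thm:pos}. \qed

\begin{thebibliography}{MNSS26}

\bibitem[Bou91]{Bo} J. Bourgain, $L^p$-estimates for oscillatory integrals in several variables, \emph{Geom. Funct. Anal.} 1 (1991).

\bibitem[CS72]{CS} L. Carleson and P. Sj\"olin, Oscillatory integrals and a multiplier problem for the disc, \emph{Studia Math.} 44 (1972).

\bibitem[CPZ25]{CPZ} A. Cohen, C. Pohoata and D. Zakharov, Lower bounds for incidences, \emph{Invent. Math.} (2025).

\bibitem[GGW22]{GGW} S. Gan, S. Guo and H. Wang, A restricted projection problem for fractal sets in $\R^n$, arXiv:2211.09508.

\bibitem[GWZ24]{GWZ} S. Guo, H. Wang and R. Zhang, A dichotomy for H\"ormander-type oscillatory integral operators, \emph{Invent. Math.} 238 (2024).

\bibitem[Heb93]{He} W. Hebisch, Multiplier theorem on generalized Heisenberg groups, \emph{Colloq. Math.} 65 (1993).

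\bibitem[HS12]{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} 175 (2012).

\bibitem[H\"or73]{Ho} L. H\"ormander, Oscillatory integrals and multipliers on $FL^p$, \emph{Ark. Mat.} 11 (1973).

\bibitem[Jui09]{Ju} N. Juillet, Geometric inequalities and generalized Ricci bounds in the Heisenberg group, \emph{Int. Math. Res. Not.} (2009).

\bibitem[Kau68]{Ka} R. Kaufman, On Hausdorff dimension of projections, \emph{Mathematika} 15 (1968).

\bibitem[LPT94]{LPT} P.-L. Lions, B. Perthame and E. Tadmor, A kinetic formulation of multidimensional scalar conservation laws and related equations, \emph{J. Amer. Math. Soc.} 7 (1994).

\bibitem[M\"ul89]{Mu1} D. M\"uller, On Riesz means of eigenfunction expansions for the Kohn-Laplacian, \emph{J. Reine Angew. Math.} 401 (1989).

\bibitem[M\"ul90]{Mu2} D. M\"uller, A restriction theorem for the Heisenberg group, \emph{Ann. of Math.} 131 (1990).

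\bibitem[MNSS26]{MNSS} D. M\"uller, L. Niedorf, A. Seeger and B. Stovall, Bochner--Riesz means on the Heisenberg group, arXiv:2607.02189.

\bibitem[MS94]{MS} D. M\"uller and E. M. Stein, On spectral multipliers for Heisenberg and related groups, \emph{J. Math. Pures Appl.} 73 (1994).

\bibitem[Olv59]{Ol} F. W. J. Olver, Uniform asymptotic expansions for Weber parabolic cylinder functions of large orders, \emph{J. Res. Nat. Bur. Standards} 63B (1959). See also the NIST Digital Library of Mathematical Functions, \S12.10.

\bibitem[OAI26]{OAI} OpenAI, Bochner--Riesz multipliers in three dimensions, and Local smoothing for the Euclidean wave equation, preprints (2026), github.com/openai/math.

\bibitem[RS10]{RS} K. M. Rogers and A. Seeger, Endpoint maximal and smoothing estimates for Schr\"odinger equations, \emph{J. Reine Angew. Math.} 640 (2010).

\bibitem[TVV98]{TVV} T. Tao, A. Vargas and L. Vega, A bilinear approach to the restriction and Kakeya conjectures, \emph{J. Amer. Math. Soc.} 11 (1998).

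\bibitem[Zwo12]{Zw} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
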